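\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand\bG{{\mathbb G}}
\newcommand\bK{{\mathbb K}}
\newcommand\cE{{\mathcal E}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cX{{\mathcal X}}
\newcommand\fm{{\mathfrak m}}
\newcommand\la{\triangleright}
\newcommand\ra{\triangleleft}
\newcommand\ot{\otimes}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
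\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\const}{const}
\newcommand\step[1]{\medskip\noindent{\bf #1}}

\title{Normal quantum subgroups are exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that (a) every normal quantum subgroup of a linearly reductive quantum group is linearly reductive, with no condition on the squared antipode; (b) more generally, an arbitrary Hopf algebra is faithfully coflat over its quotients by normal Hopf ideals and faithfully flat over its normal Hopf subalgebras, so that these two classes of objects are always in bijection; and (c) in characteristic zero, an irreducible representation of any quantum group restricts semisimply to every normal quantum subgroup.

The first result settles a question of Chirvasitu and the second a question of Montgomery. Antipodes are not assumed bijective.
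\end{abstract}

\section*{Introduction}

Following Parshall and Wang \cite{pw}, we view a Hopf algebra $H=\cO(\bG)$ as the function algebra of a quantum group $\bG$, and a Hopf algebra surjection $\pi:H\to K=\cO(\bK)$ as a closed subgroup $\bK\le\bG$. The subgroup is \emph{normal} if $\ker\pi$ is stable under both adjoint coactions (Definition~\ref{def:norm}), and $\bG$ is \emph{linearly reductive} if $H$ is cosemisimple.

Chirvasitu \cite[Theorem 2.2]{chi} showed that a normal subgroup of a linearly reductive quantum group is linearly reductive provided that $S^2$ preserves each simple subcoalgebra of $K$. Whether that hypothesis can be dropped was left open in \cite[Remark 2.3]{chi}. Corollary~\ref{cor:red} shows that it can.

\begin{theorem}\label{th:A}
Every left- or right-normal quantum subgroup of a linearly reductive quantum group is normal and linearly reductive.
\end{theorem}

This is a special case of a statement in which reductivity plays no part. Classically, the quotient of an affine group scheme by a normal subgroup is affine, and every affine quotient group arises in this way. The quantum version concerns the assignments
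\begin{equation}\label{eq:corr}
A\longmapsto HA^+,\qquad I\longmapsto H^{\mathrm{co}\,H/I}
\end{equation}
between normal Hopf subalgebras $A\le H$ and normal Hopf ideals $I\le H$. Building on Takeuchi's work \cite{tak79}, Schneider \cite[Theorem 1.4]{schn} proved that they match those $A$ over which $H$ is faithfully flat with those $I$ for which $H$ is faithfully coflat over $H/I$; see also \cite{tak94}. Montgomery asked whether the correspondence survives without these two conditions (\cite[\S 3.4]{mont}; see also the introduction of \cite{ms}). The closest earlier results known to us are as follows.
\begin{itemize}
\item The answer is positive if $H$ is commutative \cite{tak72}, has cocommutative coradical (\cite{mas}, \cite[Theorem 3.4.6]{mont}), or is finite-dimensional \cite{sk07}.
\item $H$ is faithfully flat over a normal $A$ if $A$ is finite-dimensional, or if $A$ is central and $H$ is Noetherian \cite{schn}.
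\item Even without normality, $H$ is faithfully flat over $A$ if $H$ is cosemisimple \cite{chi-ff}, if $A$ is semiprime Noetherian of finite global dimension, or if $A$ is commutative and either $A$ is geometrically reduced or $H$ is weakly finite \cite{sk-fail}.
\item Quotients by normal coideals are studied in \cite[\S 11]{sk-ak}, for residually finite-dimensional $H$ having an Artinian classical quotient ring.
\end{itemize}
For general Hopf subalgebras and quotients both properties fail \cite{schau}, and flatness can fail even over a finite-dimensional Hopf subalgebra \cite{sk-fail}. Normality alone turns out to be enough. The next statement combines Theorems~\ref{th:coflat} and~\ref{th:flat} with Remark~\ref{re:field}.

\begin{theorem}\label{th:B}
Let $H$ be any Hopf algebra over any field.
\begin{enumerate}[(a)]
\item $H$ is left and right faithfully coflat over $H/I$ for every normal Hopf ideal $I$.
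\item $H$ is left and right faithfully flat over every normal Hopf subalgebra.
\item The assignments \eqref{eq:corr} are mutually inverse bijections.
\end{enumerate}
\end{theorem}

In particular, induction from a normal quantum subgroup is always exact, and the flatness requirement in Schneider's notion of a strictly exact sequence \cite{schn} is redundant.

A third topic is Clifford theory \cite{clif}. It is developed in \cite[\S 3]{chi} for pairs of linearly reductive quantum groups, and Theorem~\ref{th:clif} removes that restriction.

\begin{theorem}\label{th:C}
Let $\bK\trianglelefteq\bG$ be a normal embedding of quantum groups over an algebraically closed field. The sets of $\bK$-composition factors of the irreducible $\bG$-representations partition $\widehat\bK$. In characteristic zero every irreducible $\bG$-representation is semisimple over $\bK$.
\end{theorem}

The proofs rest on one observation: $\ker\pi$ annihilates, under the adjoint \emph{action}, the coefficients of the adjoint \emph{coaction} on $K$. This supplies a weak form of commutativity (Proposition~\ref{pr:swap}), which replaces the exterior powers of the classical argument. Deriving projectivity from the absence of costable ideals is a familiar strategy, used extensively by Skryabin \cite{sk07}; here that commutativity allows us to do without his finiteness assumptions on $H$. Part (b) of Theorem~\ref{th:B} is then reduced, by repeated use of part (a), to Takeuchi's theorem on commutative Hopf algebras.

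\section{Preliminaries}

The ground field $k$ is algebraically closed, except in Remark~\ref{re:field}. We refer to \cite{mont,dnr} for background.

\begin{notation}
The following conventions are used throughout.
\begin{itemize}
\item We write $\Delta(h)=h_1\ot h_2$ and $A^+=A\cap\ker\varepsilon$. For a given surjection $\pi$ we put $\bar h=\pi(h)$.
\item Comodules are right comodules. They form the category $\cM^H$, and $\widehat\bG$ is the set of isomorphism classes of simple $\cO(\bG)$-comodules. For a Hopf subalgebra $A\le H$, the category of right $A$-modules in $\cM^H$ is $\cM^H_A$.
\item The adjoint actions are $h\la x=h_1xS(h_2)$ and $x\ra h=S(h_1)xh_2$. Thus
\begin{equation}\label{eq:comm}
hx=(h_1\la x)h_2,\qquad xh=h_1(x\ra h_2).
\end{equation}
\item The adjoint coactions are both written with the coefficient on the left:
\[
\ad_l(h)=h_1S(h_3)\ot h_2,\qquad \ad_r(h)=S(h_1)h_3\ot h_2 .
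\]
\item ``By symmetry'' means by passing to $H^{\mathrm{op,cop}}$. This is a Hopf algebra with the same antipode, in which $\la$ and $\ra$ are interchanged, as are $\ad_l$ and $\ad_r$.
\end{itemize}
\end{notation}

\begin{definition}\label{def:norm}
A Hopf ideal $I\le H$ is \emph{left-normal} if $\ad_l(I)\subseteq H\ot I$, \emph{right-normal} if $\ad_r(I)\subseteq H\ot I$, and \emph{normal} if it is both. The same words are applied to the surjection $H\to H/I$ and to the corresponding quantum subgroup. A Hopf subalgebra $A\le H$ is \emph{normal} if $H\la A\subseteq A$ and $A\ra H\subseteq A$.
\end{definition}

If $A$ is normal then $HA^+=A^+H$ is a normal Hopf ideal. If $\pi:H\to K$ is a normal surjection then
\begin{equation}\label{eq:kernel}
\{h\mid h_1\ot\bar h_2=h\ot1\}=\{h\mid \bar h_1\ot h_2=1\ot h\}
\end{equation}
is a normal Hopf subalgebra, called the \emph{Hopf kernel} of $\pi$ and denoted by $H^{\mathrm{co}\,K}$. For these standard facts see \cite[\S 1]{schn} and \cite[\S 3.4]{mont}. We also need the following one.

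\begin{lemma}\label{le:simple}
A non-zero right ideal of a Hopf algebra that is also a right coideal contains $1$.
\end{lemma}
\begin{proof}
Since $a=\varepsilon(a_1)a_2$, it contains some $a$ with $\varepsilon(a)=1$. It then contains $a_1S(a_2)=1$.
\end{proof}

\subsection{Induction and flatness}

For a surjection $H\to K$, the restriction functor $\cM^H\to\cM^K$ has the right adjoint $\Ind=-\mathbin{\Box}_KH$. We say that $H$ is \emph{left faithfully coflat} over $K$ if $\Ind$ is exact and faithful; the right-hand notion is symmetric. We use three results of Takeuchi. The first two are special cases of \cite[Theorems 1 and 2]{tak79} and need no assumption on antipodes (see \cite[\S 1]{sk-tak}). The third is \cite[Theorem 3.1]{tak72}.

\begin{theorem}\label{th:tak}
Let $\pi:H\to K$ be a normal surjection.
\begin{enumerate}[(a)]
\item Suppose that $\ker\pi=HA^+$ for a Hopf subalgebra $A$ over which $H$ is left faithfully flat. Then $A=H^{\mathrm{co}\,K}$, and $M\mapsto M/MA^+$ is an equivalence $\cM^H_A\to\cM^K$.
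\item Suppose that $H$ is right faithfully coflat over $K$, and put $A=H^{\mathrm{co}\,K}$. Then $\ker\pi=HA^+$ and $H$ is right faithfully flat over $A$.
\item A commutative Hopf algebra is faithfully flat over each of its Hopf subalgebras.
\end{enumerate}
\end{theorem}

\section{Normal subgroups and automatic exactness}\label{se:exact}

In this section $\pi:H\to K$ is a Hopf algebra surjection.

\begin{theorem}\label{th:coflat}
Let $\pi$ be normal, with Hopf kernel $A$. Then $H$ is left and right faithfully coflat over $K$. Consequently $\ker\pi=HA^+$, and $H$ is left and right faithfully flat over $A$.
\end{theorem}

\begin{corollary}\label{cor:red}
If $H$ is cosemisimple and $\pi$ is left- or right-normal, then $\pi$ is normal and $K$ is cosemisimple.
\end{corollary}
\begin{proof}
Normality is obtained as in \cite[Lemma 2.5 and proof of Theorem 2.2]{chi}. The antipode of $H$ is bijective and $S^2$ preserves every finite-dimensional subcoalgebra $C$ \cite[Corollary 5.4.6, Theorem 7.3.7]{dnr}. So $S^2$ maps $C\cap\ker\pi$ onto itself, and $S(\ker\pi)=\ker\pi$. The identity $(S\ot S)\ad_l=\ad_r S$ now shows that left and right normality are equivalent.

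By Theorem~\ref{th:coflat} the functor $\Hom^K(k,-)\cong\Hom^H(k,\Ind(-))$ is exact. Hence so is $\Hom^K(X,-)\cong\Hom^K(k,-\ot X^*)$ for every finite-dimensional $K$-comodule $X$, and $K$ is cosemisimple.
\end{proof}

We now prepare the proof of the theorem, assuming from here on that $\pi$ is normal and $A=H^{\mathrm{co}\,K}$.

\subsection{Adjoint coefficients}

Regard $H$ and $K$ as commuting subalgebras of $H\ot K$. There are algebra maps $\delta,\lambda:H\to H\ot K$ and, by normality, well-defined linear maps $\beta,\gamma:K\to H\ot K$, given by
\[
\delta(h)=h_1\ot\bar h_2,\quad \lambda(h)=h_2\ot\bar h_1,\quad
\beta(\bar h)=h_1S(h_3)\ot\bar h_2,\quad \gamma(\bar h)=S(h_1)h_3\ot\bar h_2 .
\]
The antipode axiom gives, for $h\in H$ and $y\in K$,
\begin{align}
\delta(h)\beta(y)&=\beta(\bar h_1y)\,h_2,\label{eq:db}\\
\lambda(h)&=h_1\,\gamma(\bar h_2).\label{eq:lg}
\end{align}
For $f\in K^*$ put $\alpha_f=(\id\ot f)\beta:K\to H$, and let $Z\subseteq H$ be the span of all $\alpha_f(y)$. This is the coefficient space of the left $H$-comodule $(K,\beta)$, so it is a subcoalgebra.

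\begin{lemma}\label{le:Z}
For $z\in Z$ and $h\in H$, the elements $h\la z$ and $S(z)\ra h$ depend only on $\bar h$.
\end{lemma}
\begin{proof}
Put $\beta^-=(\id\ot S)\beta$. For $g,h\in H$ we have
\begin{align*}
\beta^-(\bar h_1)\beta(\bar h_2\bar g)
&=h_1S(h_3)h_4\,g_1S(g_3)S(h_6)\ot S(\bar h_2)\bar h_5\bar g_2\\
&=h\la\bigl(g_1S(g_3)\bigr)\ot\bar g_2 .
\end{align*}
The left-hand side vanishes for $h\in\ker\pi$, so $(\ker\pi)\la Z=0$. By symmetry $Z'\ra\ker\pi=0$, where $Z'$ is the coefficient space of $\gamma$. The identity
\[
S\bigl(g_1S(g_3)\bigr)\ot\bar g_2=\bigl((S(g_1)g_3)\ra S(g_4)\bigr)\ot\bar g_2
\]
shows that $S(Z)\subseteq Z'\ra H$. As $\ker\pi$ is an ideal, $S(Z)\ra\ker\pi=0$.
\end{proof}

\subsection{Homogeneous bundles}

A finite-dimensional $K$-comodule $X$ is described by its invertible matrix of coefficients $u_X\in\End(X)\ot K$, and $f\in K^*$ acts on $X$ by $f_X=(\id\ot f)u_X$. If $X$ is simple then the $f_X$ exhaust $\End(X)$. Linear maps defined on $H$ are applied to matrices entrywise.

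Define a linear category $\cE$ whose objects are the finite-dimensional $K$-comodules, with
\[
\cE(X,Y)=\{x\in\Hom_k(X,Y)\ot H\mid \lambda(x)\,u_X=u_Y\,x\}
\]
and with matrix multiplication as composition. Classically, these are all the maps between the vector bundles on $\bK\backslash\bG$ attached to $X$ and $Y$, equivariant or not. We record some immediate properties.
\begin{enumerate}[(E1)]
\item $K$-colinear maps belong to $\cE$, as constant matrices, and $\cE(k,X)=\Ind X$.
\item $\cE(X,Y)$ is an $H$-comodule under $\Delta$. Since $x=(\varepsilon\ot\id)\Delta(x)$, each non-zero subcomodule contains some $x$ with $\varepsilon(x)\ne0$.
\item If $V$ is a finite-dimensional $H$-comodule with matrix $v\in\End(V)\ot H$, then $\lambda(v)=u_Vv$. So $v$ is an isomorphism in $\cE$ from the trivial comodule $k^{\dim V}$ to $V$.
\item Let $0\to X'\xrightarrow{\iota}X\xrightarrow{p}X''\to0$ be an exact sequence of comodules. Then $\iota$ has a retraction $r$ in $\cE$ if and only if $p$ has a section $s$ in $\cE$; either is obtained from the other by solving $\iota r+sp=1$. We then say that the sequence \emph{splits in $\cE$}.
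\end{enumerate}
Finally, put
\[
\phi_X=(\id\ot\beta)u_X\in\End(X)\ot H\ot K,\qquad
\rho_X(f)=(\id\ot\alpha_f)u_X,\qquad B_X=\rho_X(K^*).
\]
The space $B_X$ is finite-dimensional, its elements have entries in $Z$, and $\phi_X\in B_X\ot K$.

\begin{lemma}\label{le:rho}
\begin{enumerate}[(a)]
\item $\rho_X$ is an algebra map $K^*\to\cE(X,X)$, and $\phi_X$ is invertible in $B_X\ot K$.
\item $\pi(\rho_X(f))=u_Xf_Xu_X^{-1}$. If $V$ is as in {\rm(E3)}, then $\rho_V(f)=vf_Vv^{-1}$.
\item $\delta(x)\,\phi_X=\phi_Y\,x$ for all $x\in\cE(X,Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
From $\alpha_f(\bar h)=h_1f(\bar h_2)S(h_3)$ we read off (b) and the identities
\[
\alpha_f*\alpha_g=\alpha_{f*g},\qquad \alpha_\varepsilon=\varepsilon(-)1,\qquad
\lambda(\alpha_f(y))=\alpha_f(y_2)\ot y_1S(y_3).
\]
The first two say that $\rho_X$ is an algebra map. Equivalently, $\phi=\phi_X\in B_X\ot K$ satisfies $(\id\ot\Delta)\phi=\phi_{12}\phi_{13}$ and $(\id\ot\varepsilon)\phi=1$, so it has the inverse $(\id\ot S)\phi$. The third says that $\rho_X(f)\in\cE(X,X)$. For (c), apply the linear map $h\ot y\mapsto\beta(y)h$ to the entries of $\lambda(x)u_X=u_Yx$ and use \eqref{eq:db}.
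\end{proof}

For the next three results fix a simple $K$-comodule $W$, and abbreviate $u=u_W$, $\phi=\phi_W$, $B=B_W$ and $R=\cE(W,W)$. Thus $B\subseteq R\subseteq\End(W)\ot H$, and also $1\ot A\subseteq R$.

\begin{proposition}\label{pr:swap}
Let $I$ be a two-sided ideal of $B$ and $x\in R$. If $Ix=0$ then $xI=0$.
\end{proposition}
\begin{proof}
Put $\cX=\{x\in R\mid Ix=0\}$, a $B$-sub-bimodule of $R$. Let $T\subseteq Z$ and $U\subseteq H$ be the spans of the matrix entries of the elements of $I$ and of $\cX$, respectively. We show that $TU=0$, and then that $UT=0$.

For $x\in\cX$, Lemma~\ref{le:rho} gives
\begin{equation}\label{eq:stab}
\delta(x)=\phi x\phi^{-1}\in\cX\ot K .
\end{equation}
Write $\delta(x)=\sum_s x^s\ot y_s$ with $x^s\in\cX$. By \eqref{eq:lg} we have $\lambda(x)=\sum_sx^s\gamma(y_s)$, so $I\lambda(x)=0$ and therefore $Iux=I\lambda(x)u=0$. Applying functionals $f\in K^*$ yields $I\End(W)x=0$. Inserting matrix units, we see that any entry of an element of $I$ times any entry of $x$ is zero. That is, $TU=0$.

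Next, we claim that
\begin{equation}\label{eq:U}
\delta(U)\subseteq U\ot K,\qquad \lambda(U)\subseteq U\ot\pi(Z).
\end{equation}
The first inclusion follows from \eqref{eq:stab}. For the second, $\lambda(x_{ij})=\sum_{l,m}x_{lm}\ot u_{il}S(u_{mj})$. Here $u_{il}S(u_{mj})$ is an entry of $ue_{lm}u^{-1}$, with $e_{lm}$ a matrix unit, and so lies in $\pi(Z)$ by Lemma~\ref{le:rho}(b).

Now let $h\in U$, $t\in T$ and $c\in Z$. By \eqref{eq:comm}, Lemma~\ref{le:Z} and \eqref{eq:U},
\[
S(c)h=h_1\bigl(S(c)\ra h_2\bigr)\in UH,\qquad
ht=(h_1\la t)h_2\in(Z\la T)\,U .
\]
Since $Z$ is a subcoalgebra, $Z\la T\subseteq HT\,S(Z)$. Hence $UT\subseteq HT\,S(Z)\,U\subseteq HTUH=0$.
\end{proof}

\begin{lemma}\label{le:central}
Every non-zero $B$-sub-bimodule of $R$ contains a non-zero element of $1\ot A$.
\end{lemma}
\begin{proof}
As $B$ is finite-dimensional, the bimodule contains a simple sub-bimodule $N$, and $\fm N=0$ for some maximal ideal $\fm$ of $B$. By Proposition~\ref{pr:swap} also $N\fm=0$. So $N$ is a non-zero bimodule over the matrix algebra $B/\fm$, and it contains an element $x\neq0$ commuting with $B$.

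This $x$ commutes with $\phi$, so $\delta(x)=x$ by Lemma~\ref{le:rho}(c). Its entries therefore lie in $A$, and $\lambda(x)=x$ by \eqref{eq:kernel}. The equation defining $R$ becomes $xu=ux$. Thus $x$ commutes with $\End(W)$, and $x\in1\ot A$.
\end{proof}

\begin{lemma}\label{le:embed}
Let $V\ne0$ be a finite-dimensional $H$-subcomodule of $\Ind W$. The action of $K^*$ on $V$ factors through a faithful action of $B$. Every simple $B$-module, and in particular $W$, is both a $K$-subcomodule and a quotient $K$-comodule of $V$.
\end{lemma}
\begin{proof}
For $\xi\in\cE(k,W)$, Lemma~\ref{le:rho}(c) reads $\delta(\xi)=\phi\xi$. So $f\in K^*$ acts on $V$ as left multiplication by $\rho_W(f)$. The counit of the adjunction restricts to a $K$-colinear map $p=\varepsilon|_V:V\to W$, which is non-zero by (E2) and hence onto. If $f_V=0$, then $\rho_W(f)p=p\rho_V(f)=0$ by parts (c) and (b) of Lemma~\ref{le:rho}, so $\rho_W(f)=0$. Thus $B$ acts faithfully on $V$, and $W$ is a $B$-module.

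Let $\fm$ be a maximal ideal of $B$. Choose a shortest product of maximal ideals, repetitions allowed, that equals zero. Since $\fm$ is prime, it is one of the factors. By Proposition~\ref{pr:swap} every cyclic rotation of the product is zero as well. Hence $\fm N=N\fm=0$, where $N$ is the product of the remaining factors in cyclic order ($N=B$ if there are none), and $N\neq0$ by minimality. By faithfulness $NV\neq0$. This submodule is killed by $\fm$, while $N\fm V=0$ forces $\fm V\neq V$. So the simple $B/\fm$-module is both a submodule and a quotient of $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coflat}]
Call an object of $\cE$ \emph{good} if it is a retract in $\cE$ of a trivial comodule. By (E3), restrictions of finite-dimensional $H$-comodules are good.

\step{Step 1: a surjection $p:X\to W$ with $X$ good and $W$ simple has a section in $\cE$.}
Write $1_X=\sum_s\xi_s\eta_s$ with $\xi_s\in\cE(k,X)$ and $\eta_s\in\cE(X,k)$. The vectors $\varepsilon(\xi_s)$ span $X$, so $p\,\varepsilon(\xi)\ne0$ for some $\xi\in\cE(k,X)$. In particular $\Ind W\neq0$, and by Lemma~\ref{le:embed} $W$ embeds in a finite-dimensional $H$-comodule. By (E3) and (E2) there is then some $\eta\in\cE(W,k)$ with $\varepsilon(\eta)\ne0$.

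Consider the subspace
\[
M=p\,\cE(W,X)\subseteq R .
\]
It is a right ideal and an $H$-subcomodule. It is non-zero, because $\varepsilon(p\xi\eta)=p\,\varepsilon(\xi)\varepsilon(\eta)$ is an operator of rank one. For $x\in M$ we have $\phi x=\delta(x)\phi\in M\ot K$, so $BM\subseteq M$. Lemma~\ref{le:central} therefore shows that $\{a\in A\mid 1\ot a\in M\}$ is non-zero. This set is a right ideal and a right coideal of $A$, so it contains $1$ by Lemma~\ref{le:simple}. Thus $1_W\in M$, as required.

\step{Step 2: if $X$ is good, every sequence $0\to X'\to X\to X''\to0$ splits in $\cE$.}
We induct on $\dim X$ and may assume $X'\neq X$. Choose a maximal subcomodule $X_1\supseteq X'$ of $X$. By Step 1 and (E4) the inclusion $X_1\to X$ has a retraction in $\cE$, so $X_1$ is good. By induction $X'\to X_1$ has a retraction too. The composite of the two splits the sequence. In particular $X'$ and $X''$ are good.

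\step{Step 3: conclusion.}
Because $\pi$ is onto, every finite-dimensional $K$-comodule is a subquotient of a finite-dimensional $H$-comodule. By Step 2 all objects of $\cE$ are good and all short exact sequences split in $\cE$. Hence $\Ind=\cE(k,-)$ is exact on finite-dimensional comodules and kills no non-zero one. It commutes with filtered colimits, so it is exact and faithful on $\cM^K$. Right coflatness follows by symmetry, and the remaining claims follow from Theorem~\ref{th:tak}(b) and its mirror image.
\end{proof}

\begin{remark}
Normality cannot be weakened to the equality \eqref{eq:kernel}. As noted in \cite[Example 2.8]{chi}, a Borel subgroup of a complex semisimple group satisfies that equality without being reductive.
\end{remark}

\section{Clifford theory}

We keep the normal surjection $\pi:H=\cO(\bG)\to K=\cO(\bK)$ and the notation of Section~\ref{se:exact}. For $V\in\widehat\bG$, let $\const(V)\subseteq\widehat\bK$ be the finite set of composition factors of $V$ over $\bK$.

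\begin{theorem}\label{th:clif}
Let $\bK\trianglelefteq\bG$ be any normal embedding.
\begin{enumerate}[(a)]
\item For $V\in\widehat\bG$, each member of $\const(V)$ is both a subrepresentation and a quotient of $V|_\bK$.
\item The sets $\const(V)$, $V\in\widehat\bG$, partition $\widehat\bK$.
\item If $\operatorname{char}k=0$, then $V|_\bK$ is semisimple for every $V\in\widehat\bG$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $W$ be a simple quotient of $V|_\bK$. By adjunction $V$ embeds in $\Ind W$. Lemma~\ref{le:embed} then proves (a), and identifies $\const(V)$ with the set of simple $B_W$-modules. By (a), any member of $\const(V)$ can serve as $W$, so $\const(V)$ is determined by any one of its members. Every simple $K$-comodule is a subquotient of some $H$-comodule, and hence of a simple one. This proves (b).

For (c) it is enough to show that $B_W$ is semisimple. If it is not, Lemma~\ref{le:central} applied to its radical produces a non-zero nilpotent element of the subcoalgebra $D=A\cap Z$. Since $A^+\subseteq\ker\pi$, Lemma~\ref{le:Z} and \eqref{eq:comm} show that $A$ commutes with $Z$. So $D$ is central in $A$. The inverse of a matrix with central entries has central entries, so $S$ takes central subcoalgebras of $A$ to central subcoalgebras. The $S^n(D)$, $n\ge0$, therefore generate a commutative Hopf subalgebra. It is reduced by Cartier's theorem \cite[\S 11.4]{wat}, a contradiction.
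\end{proof}

When $S^2=\id$, part (c) can also be deduced from the costability of the Jacobson radical in comodule algebras \cite[Theorem 1]{gord}. Its hypothesis on the characteristic is needed already for group schemes, as the following standard example shows.

\begin{example}
In characteristic $p$, let $\mathfrak g$ be the restricted Heisenberg Lie algebra with $[x,y]=z$, $x^{[p]}=y^{[p]}=0$ and $z^{[p]}=z$. It acts irreducibly on $k[t]/(t^p)$ by $x=d/dt$, $y=t$, $z=1$. The restriction to the abelian ideal $\langle y,z\rangle$ is not semisimple.
\end{example}

\section{Normal Hopf subalgebras and automatic flatness}

We turn to the other half of the correspondence. Throughout this section $A\le H$ is a normal Hopf subalgebra.

\begin{theorem}\label{th:flat}
$A$ is the Hopf kernel of $H\to H/HA^+$, and $H$ is left and right faithfully flat over $A$.
\end{theorem}

Two lemmas are needed. The first is a dual form of Lemma~\ref{le:Z}.

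\begin{lemma}\label{le:quot}
There is a normal Hopf ideal $I\le H$ such that $I\la A=0$ and
\[
\ad_l(H)+\ad_r(H)\subseteq A\ot H+H\ot I .
\]
\end{lemma}
\begin{proof}
Let $A^\perp\subseteq H^*$ be the annihilator of $A$, and let $N$ be the span of the elements $(\xi\ot\id)\ad_l(h)$ with $\xi\in A^\perp$ and $h\in H$. It is the smallest subspace such that
\begin{equation}\label{eq:N}
\ad_l(H)\subseteq A\ot H+H\ot N .
\end{equation}
Define $N'$ in the same way using $\ad_r$. Expanding the right-hand sides and cancelling antipodes verifies, for $h\in H$ and $a\in A$, the identities
\begin{align}
S(h_1)h_3\ot h_2&=\bigl(S(h_1S(h_3))\ra h_4\bigr)\ot h_2,\label{eq:i1}\\
h_1S(h_3)\ot S(h_2)&=\bigl(h_1\la(S(h_4)S^2(h_2))\bigr)\ot S(h_3),\label{eq:i2}\\
h_1S(h_3)\ot(h_2\la a)&=\bigl((h_1\la S(a_1))\ot1\bigr)\,\Delta(h_2\la a_2).\label{eq:i3}
\end{align}
We deduce the following properties of $N$.
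\begin{itemize}
\item $N=N'$. By \eqref{eq:N} and the normality of $A$, the right-hand side of \eqref{eq:i1} lies in $A\ot H+H\ot N$. So $N'\subseteq N$, and the converse holds by symmetry.
\item $S(N)\subseteq N$. The right-hand side of \eqref{eq:i2} equals $((h_1\la-)\ot\id)\ad_l(S(h_2))$, which lies in $A\ot H+H\ot N$. Now apply $\xi\ot\id$ with $\xi\in A^\perp$.
\item $N\la A=0$, because the right-hand side of \eqref{eq:i3} lies in $A\ot A$.
\item $N$ is a coideal, because $N^\perp=\{f\in H^*\mid h_1f(h_2)S(h_3)\in A\text{ for all }h\}$ is a unital subalgebra of $H^*$.
\item $\ad_l(N)\subseteq H\ot N$. Indeed, $N=H\cdot A^\perp$ for the right $H^*$-module structure given by the left coaction $\ad_l$, and $A^\perp$ is a two-sided ideal of $H^*$.
\end{itemize}
Thus $I=HNH$ is a Hopf ideal with $I\la A=0$, and it satisfies the required inclusion. By symmetry it remains only to prove left normality. Since
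\[
\ad_l(gh)=(g_1\ot g_2)\ad_l(h)(S(g_3)\ot1),
\]
it suffices to show that $\ad_l(nh)\in H\ot I$ for $n\in N$ and $h\in H$. By this formula and \eqref{eq:N}, $\ad_l(nh)$ is congruent modulo $H\ot I$ to a sum of terms
\[
n_1aS(n_3)\ot n_2y=\bigl((n_1\la a)\ot1\bigr)\,\ad_l(n_2)\,(1\ot y),\qquad a\in A,\ y\in H.
\]
These lie in $H\ot I$, by the last three properties listed above.
\end{proof}

\begin{lemma}\label{le:cocent}
If $\ad_l(H)+\ad_r(H)\subseteq A\ot H$ and $HA^+=H^+$, then $A=H$.
\end{lemma}
\begin{proof}
Let $V$ be a simple $H$-comodule, with matrix $v$ and coefficient coalgebra $C_V$. The entries of $v$ are linearly independent, so the hypothesis gives
\[
C_VS(C_V)\subseteq A,\qquad S(C_V)C_V\subseteq A .
\]
Put $D_V=C_VA\subseteq H$, an object of $\cM^H_A$. Note that $D_V\ne D_VA^+$, since $\varepsilon(D_V)\neq0$.

Multiplication by $v$ embeds $V\ot A$, with the diagonal coaction, into $k^{\dim V}\ot H$ as an object of $\cM^H_A$. The image is stable under $\End(V)$, because $v^{-1}\End(V)v\subseteq\End(V)\ot A$. So the image consists of all column vectors with entries in $D_V$. Hence
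\begin{equation}\label{eq:VA}
V\ot A\cong D_V^{\oplus\dim V}\quad\text{in }\cM^H_A,
\end{equation}
and $D_V$ is a projective right $A$-module.

The object $D_V$ is also simple. Let $D\subseteq D_V$ be a non-zero subobject. Then $S(C_V)D$ is a right ideal and a right coideal of $A$. It is non-zero because $1\in C_VS(C_V)$, so it equals $A$ by Lemma~\ref{le:simple}. Therefore
\[
D_V=C_VS(C_V)D\subseteq AD\subseteq DA=D,
\]
where the second inclusion follows from $ad=d_1(a\ra d_2)$.

Every non-zero object of $\cM^H_A$ contains a simple $H$-comodule $V$, and hence a non-zero image of $V\ot A$. By \eqref{eq:VA} it contains a copy of $D_V$. So $H$ is the union of a continuous well-ordered chain of subobjects that starts at $A$ and has successive quotients of the form $D_V$. These are projective over $A$, whence $H\cong A\oplus\bigoplus_iD_{V_i}$ as a right $A$-module. Each summand contributes a non-zero subspace to the one-dimensional space $H/HA^+$. So there are no summands $D_{V_i}$, and $H=A$.
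\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Let $A'\supseteq A$ be the Hopf kernel of $H\to H/HA^+$. By Theorem~\ref{th:coflat}, $H$ is faithfully flat over $A'$ on both sides and $H(A')^+=HA^+$. We have to prove that $A=A'$.

\step{Step 1: reduction to $HA^+=H^+$.}
By flatness,
\[
H\ot_{A'}\bigl((A')^+/A'A^+\bigr)\cong H(A')^+/HA^+=0,
\]
so $(A')^+=A'A^+$ by faithfulness. As $A$ is normal in $A'$, we may replace $H$ by $A'$. We now have $H^+=HA^+=A^+H$, and must show that $A=H$.

\step{Step 2: a central Hopf subalgebra.}
Take $I$ as in Lemma~\ref{le:quot}, put $\bar H=H/I$, and let $C$ be the Hopf kernel of $H\to\bar H$. Since $C^+\subseteq I$, we have $C^+\la A=0$, so $C$ commutes with $A$ by \eqref{eq:comm}. Then $A^+\la C=0$, and therefore $H^+\la C=HA^+\la C=0$. This means that $C$ is central in $H$. In particular $C$ is commutative.

\step{Step 3: two presentations of $\bar H$.}
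The image of $A$ in $\bar H$ is a normal Hopf subalgebra satisfying the hypotheses of Lemma~\ref{le:cocent}, so $A\to\bar H$ is onto. This surjection is normal, because $I$ is a normal Hopf ideal of $H$, and its Hopf kernel is $A_0=A\cap C$. Theorem~\ref{th:coflat}, applied to $A\to\bar H$ and to $H\to\bar H$, gives
\begin{equation}\label{eq:two}
A/AA_0^+\;\cong\;\bar H\;\cong\;H/HC^+,
\end{equation}
and shows that $H$ is faithfully flat over $C$.

\step{Step 4: conclusion.}
Multiplication
\[
\mu:A\ot_{A_0}C\longrightarrow H
\]
is a morphism in $\cM^H_C$, where the domain carries the diagonal coaction. The equivalence $M\mapsto M/MC^+$ of Theorem~\ref{th:tak}(a) sends $\mu$ to the isomorphism \eqref{eq:two}. So $\mu$ is bijective. It is also left $A$-linear, and hence
\[
C/A_0^+C\;\cong\;H/A^+H\;=\;k .
\]
Since $C$ is commutative, parts (c) and (a) of Theorem~\ref{th:tak} show that $A_0$ is the Hopf kernel of $C\to k$. Thus $C=A_0\subseteq A$, and $H=AC=A$.
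\end{proof}

\begin{remark}\label{re:field}
Theorems~\ref{th:coflat} and~\ref{th:flat} hold over any field. Extending scalars preserves normality and commutes with forming cotensor products, Hopf kernels and the ideals $HA^+$. So faithful coflatness and the equality $A=A'$ descend from the algebraic closure. The remaining assertions follow from Theorem~\ref{th:tak}(b), which is valid over any field. This completes the proof of Theorem~\ref{th:B}.
\end{remark}

\end{document}
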